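\documentclass{article}
\usepackage{amsthm, amssymb, amsmath}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pv}{\mathrm{p.v.}\!\int}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\begin{document}
\title{Breathers of the Nonlinear Schr\"odinger Equation\\ with Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We prove that the focusing cubic Schr\"odinger equation in dimension 1 has infinitely many exponentially localized breathers for every square well and every square barrier, and that the wells which carry a breather are dense among all wells. These solutions oscillate forever without radiating, although infinitely many of their frequencies lie in the continuous spectrum. Hence relaxation to solitons fails for all these equations.

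\section{Introduction}
The subject of this paper is the focusing cubic Schr\"odinger equation with an external potential,
\begin{equation}\label{NLS}
i\psi_t=-\psi_{xx}+V\psi-2|\psi|^2\psi,\qquad x\in\R,
\end{equation}
where $V$ is real, bounded and decays at infinity. This is the Gross-Pitaevskii equation of an attractive condensate in a trap. It also governs a light beam in a layered Kerr medium. In both settings the simplest trap is the square well.

Equation (\ref{NLS}) has localized solutions of the form $e^{i\lambda t}\phi(x)$. We call all of them \textit{solitons}, whether or not they are ground states. The basic question is whether these are the only states in which a wave can remain trapped. Gang and Sigal \cite{GS1} proved, for nonlinearities of higher degree and under spectral and symmetry conditions, that a solution starting near a trapped ground state converges to a ground state in a weighted $\mathcal L^2$ norm. The soliton resolution and global attractor conjectures \cite{So,Tao,Ko} predict, apart from exceptional cases, a similar relaxation for solutions of any size.

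The expected mechanism is radiation. A trapped nonlinear oscillation has harmonics in the continuous spectrum, and each of them should carry energy to infinity \cite{Si,SW2}. For a \textit{breather}, that is, a localized solution whose modulus is periodic in time and not constant, infinitely many emission amplitudes have to vanish at once. This happens for $V=0$ \cite{SY}, and for even solutions when $V$ is a delta function \cite{HZ,DP}. Both problems are completely integrable. No such structure is known for a square well, and solitons scattered by a layer of this kind are found to radiate \cite{KQ}.

Our main result is that breathers nevertheless exist in the square well. Equation (\ref{NLS}) has infinitely many of them for \textit{every} depth and \textit{every} width, and the same is true for every square barrier. The nonlinearity is the physical one, and no parameter of the equation is tuned.

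The phenomenon is not confined to these potentials. We show that every continuous well, that is, every continuous $V\le0$ vanishing at infinity, is a uniform limit of piecewise constant wells which carry breathers. Thus relaxation of all solutions to solitons is never stable under small bounded perturbations of the well. In particular the global attractor conjecture, in the form in which it is asserted for an open dense set of equations \cite{Ko}, is false in the class of equations (\ref{NLS}) with a well.

Our potentials are discontinuous, and our breathers have large amplitude compared with the depth of the well. So there is no conflict with the asymptotic stability of ground states. We do not decide whether the breathers are stable, or whether they exist for some smooth potential $V\ne0$. The versions of soliton resolution for generic initial data, or for a residual set of potentials, are not affected.

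The study of relaxation near a soliton goes back to Soffer and Weinstein \cite{SW1} and to Buslaev and Perelman \cite{BP}. Gang and Sigal \cite{GS2} described the radiative damping of a soliton oscillating near the bottom of a well, assuming a Fermi golden rule. Under an assumption of the same type and a repulsivity condition, Cuccagna and Maeda \cite{CM} proved that small solutions of the one-dimensional cubic equation with a potential select a single soliton. For large solutions with a defocusing nonlinearity, Soffer and Stewart \cite{SS} obtained a decomposition into a free wave and a weakly localized part.

Most rigorous results on breathers of non-integrable field equations are negative. We mention Sigal \cite{Si}, Birnir, McKean and Weinstein \cite{BMW}, Denzler \cite{De}, Kowalczyk, Martel and Mu\~noz \cite{KMM}, and Alejo and Corcho \cite{AC}. The splitting of the breathers of \cite{SY} by localized potentials is studied numerically in \cite{Mar}. Blank, Chirilus-Bruckner, Lescarret and Schneider \cite{BCLS} constructed breathers for a wave equation in a periodic step medium, designed so that all the relevant harmonics fall into spectral gaps. In our case the medium is homogeneous at infinity and there are no such gaps. We know of no earlier example of a breather of (\ref{NLS}) with a bounded, compactly supported $V\neq0$.

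Our approach uses the Lax pair of Zakharov and Shabat \cite{ZS} on each interval where $V$ is constant. On such an interval we apply two Darboux transformations \cite{MS,TU} to a soliton; for Darboux transformations of elliptic solutions see also \cite{CP}. The difficulty is that $\psi$ and $\psi_x$ must match at each jump of $V$ for all times. The key point is that, for a suitable pair of transformations, $|\psi|$ is constant in time at the jump, and $\psi_x/\psi$ is an explicit periodic function of $t$ which does not depend on the local value of $V$. Such a solution crosses the jump without radiating. The function in question is the profile of the Akhmediev breather \cite{AK} at its instant of greatest compression, with the roles of $x$ and $t$ exchanged. In this way infinitely many matching conditions reduce to two equations for each bounded interval, which we solve by topological arguments. The use of the time part of the Lax pair at a boundary is familiar from the theory of integrable boundary value problems, see \cite{BT,LF}.

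Section \ref{s2} contains the definitions, the matching conditions and the main theorems. In Section \ref{s3} we collect the properties of Darboux transformations that we need. In Section \ref{s4} we construct a breather from any solution of the matching conditions. These conditions are solved in Section \ref{s5}, using estimates on elliptic integrals which are proved in Appendix \ref{app}.

Subindices $t,x$ and primes denote derivatives. We write $\mathcal L^p$ and $\mathcal H^s$ for the Lebesgue and Sobolev spaces, and
$$
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
J=\sigma_3\sigma_1=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
$$
A bar over a matrix denotes entrywise complex conjugation.

\section{Properties of (\ref{NLS}), Conditions and Results}\label{s2}
\subsection{Hamiltonian Structure}
Equation (\ref{NLS}) is the Hamiltonian system with energy
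$$
H(\psi)=\frac12\int\big(|\psi_x|^2+V|\psi|^2-|\psi|^4\big)\,dx .
$$
For real $V\in\mathcal L^\infty$ and any initial datum in $\mathcal H^1$ it has a unique solution in $C(\R,\mathcal H^1)$, and $H(\psi)$ and $\|\psi\|_2$ are conserved \cite{Caz}. The local form of the second conservation law is
\begin{equation}\label{current}
\partial_t|\psi|^2=-2\,\partial_x\im(\bar\psi\psi_x).
\end{equation}
We also use the scaling
\begin{equation}\label{scaling}
\psi(t,x)\mapsto\gamma\psi(\gamma^2t,\gamma x),\qquad V(x)\mapsto\gamma^2V(\gamma x),\qquad\gamma>0,
\end{equation}
which maps solutions to solutions.

\subsection{Solitons and Breathers}
Let $a_0<\dots<a_N$ with $N\ge1$, and put
$$
I_0=(-\infty,a_0],\qquad I_j=[a_{j-1},a_j]\quad(1\le j\le N),\qquad I_{N+1}=[a_N,\infty).
$$
A \textit{step potential} takes a constant value $V_j$ inside each $I_j$, with $V_0=V_{N+1}=0$. It is a \textit{step well} if $V_1,\dots,V_N<0$.

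Let $V$ be a step potential and $e^{i\lambda t}\phi(x)$ a soliton with $\lambda>0$ and $\phi$ real. This means that $\phi$ is a $C^1$ function which tends to zero at infinity and satisfies, on each $I_j$,
\begin{equation}\label{soliton}
\phi''=\lambda_j\phi-2\phi^3,\qquad \lambda_j:=\lambda+V_j .
\end{equation}
The quantity
\begin{equation}\label{energy}
E_j:=\phi'^2-\lambda_j\phi^2+\phi^4
\end{equation}
is constant on $I_j$, and $E_0=E_{N+1}=0$. Conversely, on an unbounded interval the nonzero solutions of (\ref{soliton}) with $E_j=0$ are $\pm\sqrt\lambda\sech(\sqrt\lambda(x-x_0))$, and they decay exponentially.

\begin{definition}
A \textit{breather} is a solution $\psi\in C(\R,\mathcal H^1)$ of (\ref{NLS}) of the form $\psi=e^{i\lambda t}v(t,x)$, where $v$ is periodic in $t$, $|v|$ is not independent of $t$, and
$$
|v(t,x)|+|v_x(t,x)|\le Ce^{-c|x|}
$$
for some constants $C,c>0$.
\end{definition}

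\subsection{Matching Conditions}
Let $\phi$ be a soliton as above and let $\Omega>0$. Our first condition is
\begin{enumerate}
\item[(BA)] $|\phi'(a_j)|>\Omega$ for $0\le j\le N$, and $E_j\ne\Omega^2$ for $1\le j\le N$.
\end{enumerate}
By (\ref{energy}), on $I_j$ we have
\begin{equation}\label{roots}
\Omega^2-\phi'^2=(\phi^2-y_1)(\phi^2-y_2),\qquad y_1+y_2=\lambda_j,\quad y_1y_2=\Omega^2-E_j .
\end{equation}
The numbers $y_1,y_2$ depend on $j$. Under (BA) they are real and nonzero, and we can order them so that
\begin{equation}\label{between}
y_1<\phi^2<y_2\quad\text{at each finite endpoint of }I_j .
\end{equation}
We put $r_2=\sqrt{y_2}$. We put $r_1=\sqrt{y_1}$ if $y_1>0$, and $r_1=i\sqrt{-y_1}$ if $y_1<0$. The zeros of $\phi^2-y_m$ are simple, because $|\phi'|=\Omega$ and $\phi\ne0$ there. Our second condition is
\begin{enumerate}
\item[(BB)] for $1\le j\le N$ and $m=1,2$,
$$
\Omega r_m\ \pv_{I_j}\frac{dx}{\phi^2-y_m}\in i\pi\mathbb Z .
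$$
\end{enumerate}
When $y_m>0$ this says that the principal value integral vanishes.

\begin{theorem}\label{criterion}
Let $V$ be a step potential and suppose that the soliton $e^{i\lambda t}\phi$ and the number $\Omega$ satisfy (BA) and (BB). Then (\ref{NLS}) has a breather $e^{i\lambda t}v$ with $v$ of period $\pi/\Omega$. At each of the points $a=a_0,\dots,a_N$,
\begin{equation}\label{trace}
v(t,a)=-\phi(a),\qquad
v_x(t,a)=-\phi'(a)+\frac{2\Omega^2}{\phi'(a)+\varsigma\Lambda\cos2\Omega t},
\end{equation}
where $\Lambda=\sqrt{\phi'(a)^2-\Omega^2}$ and the sign $\varsigma=\pm1$ depends on $a$.
\end{theorem}

\begin{remark}
For every integer $l\ne0$ the $l$-th Fourier coefficient of the second function in (\ref{trace}) is nonzero. So the breather contains all the harmonics $e^{i(\lambda+2l\Omega)t}$. Infinitely many of the corresponding energies $-\lambda-2l\Omega$ lie in the continuous spectrum $[0,\infty)$ of $-\partial_x^2+V$.
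\end{remark}

\begin{remark}
Condition (BB) consists of $2N$ real equations, and there are two free parameters, $\lambda$ and $\Omega$. For $N=1$ the numbers agree, and we shall solve the equations for every potential. For $N>1$ we shall also vary the potential slightly.
\end{remark}

\subsection{Main theorems}
\begin{theorem}\label{square}
There is an absolute constant $C_0>0$ with the following property. Let $V=g\,\mathbf 1_{(0,\ell)}$, where $g\ne0$ and $\ell>0$ are arbitrary. Then for every integer $n\ge C_0\ell\sqrt{|g|}$ Equation (\ref{NLS}) has a breather $\psi_n$. The value $|\psi_n(t,0)|$ does not depend on $t$ and is comparable, up to absolute constants, to
$$
\frac n\ell\,\log\frac{n^2}{|g|\ell^2}.
$$
In particular there are infinitely many breathers which are distinct modulo phase rotations and time translations.
\end{theorem}

\begin{theorem}\label{dense}
Let a step well with jumps at $a_j^*$ and values $V_j^*$ be given, and let $\delta>0$. Then there is a step well with jumps at $a_j$ and values $V_j$, where $|a_j-a_j^*|\le\delta$ and $|V_j-V_j^*|\le\delta$, for which (\ref{NLS}) has a breather.
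\end{theorem}

Let $\mathcal S$ be the set of all $\phi\in\mathcal H^1(\R,\mathbb C)$ such that $e^{i\lambda t}\phi$ solves (\ref{NLS}) for some $\lambda\in\R$. Fix $\nu\ge0$. We say that \textit{relaxation holds} for $V$ if every solution in $\mathcal H^1$ satisfies
\begin{equation}\label{relax}
\inf_{\phi\in\mathcal S}\big\|(1+|x|)^{-\nu}(\psi(t)-\phi)\big\|_2\to0\qquad\text{as }t\to\infty .
\end{equation}
For $\nu>0$ this would follow from a decomposition of $\psi$ into a trapped soliton, solitons escaping to infinity, and radiation.

\begin{corollary}\label{cor}
Relaxation fails, even in the time average, for every square well and every square barrier. The step wells for which it fails are dense in $\{V\in\mathcal L^1\cap\mathcal L^\infty: V\le0\}$ for the $\mathcal L^1$ norm. Every continuous $V\le0$ vanishing at infinity is a uniform limit of such step wells.
\end{corollary}

\section{Properties of the Darboux Transformation}\label{s3}
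In this section $\mu$ is a real constant, $I$ is an interval, and $v$ is a smooth solution on $\R\times I$ of
\begin{equation}\label{free}
iv_t+v_{xx}-\mu v+2|v|^2v=0 .
\end{equation}

\subsection{The Lax Pair}
For $z\in\mathbb C$ put
$$
Q=\begin{pmatrix}0&v\\-\bar v&0\end{pmatrix},\qquad
U(z)=\frac z2\sigma_3+Q,\qquad
M(z)=\Big(\frac{z^2-\mu}2+|v|^2\Big)\sigma_3+zQ+\sigma_3Q_x .
$$
Equation (\ref{free}) is equivalent to
\begin{equation}\label{curv}
U_t-iM_x+i[U,M]=0,
\end{equation}
which is the compatibility condition of the linear system
\begin{equation}\label{lax}
f_x=U(k)f,\qquad f_t=iM(k)f,\qquad f(t,x)\in\mathbb C^2 .
\end{equation}
A nonzero solution of (\ref{lax}) vanishes nowhere. The following theorem is classical \cite{MS,TU}.

\begin{theorem}\label{darboux}
Let $\re k>0$, let $f$ be a nonzero solution of (\ref{lax}), and let $P(t,x)$ be the orthogonal projection onto $f(t,x)$. Put
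\begin{equation}\label{factor}
T(z)=z+\bar k-(k+\bar k)P,\qquad \tilde v=v+(k+\bar k)P_{12}.
\end{equation}
Then $\tilde v$ is a smooth solution of (\ref{free}), and its Lax matrices $\tilde U,\tilde M$ satisfy, for all $z$,
\begin{equation}\label{inter}
T_x+TU=\tilde UT,\qquad T_t+iTM=i\tilde MT .
\end{equation}
\end{theorem}

\subsection{The Twofold Transformation}
Let $k_+\ne k_-$ have positive real parts, and let $f_\pm$ be nonzero solutions of (\ref{lax}) with $k=k_\pm$. Theorem \ref{darboux}, applied with $f_+$, gives a matrix $T_+$. Since $\det T_+(z)=(z-k_+)(z+\bar k_+)$, the vector $T_+(k_-)f_-$ is a nonzero solution of the transformed linear system. A second application with this vector gives a matrix $T_-$ and a smooth solution of (\ref{free}). From now on we call this solution $\tilde v$. The product
$$
T(z):=T_-(z)T_+(z)=z^2+Az+B
$$
satisfies (\ref{inter}).

\begin{proposition}\label{twofold}
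At each point $(t,x)$, $T$ is the only monic quadratic matrix polynomial such that
\begin{equation}\label{char}
J\,\overline{T(z)}\,J^{-1}=T(-\bar z),\qquad T(k_+)f_+=T(k_-)f_-=0 .
\end{equation}
Moreover
\begin{equation}\label{recon}
\tilde v=v-A_{12},\qquad \tilde v_x=v_x-B_{12}+vA_{11}-\tilde vA_{22}.
\end{equation}
\end{proposition}

\begin{proof}
Since $J\bar PJ^{-1}=1-P$, each factor satisfies $J\overline{T_\pm(z)}J^{-1}=-T_\pm(-\bar z)$. This gives the first relation in (\ref{char}). The other two hold by construction.

Let $S$ be another monic quadratic polynomial satisfying (\ref{char}). Both $S(-\bar k_\pm)$ and $T(-\bar k_\pm)$ annihilate $J\bar f_\pm$. The zeros of $\det T$ are the four distinct points $k_\pm,-\bar k_\pm$, and they are simple. At each of them the kernel of $T$ is a line, which contains the range of the adjugate matrix of $T$ and is annihilated by $S$. Hence $ST^{-1}$ is entire. It tends to the identity at infinity, so $S=T$.

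Write $M=\frac{z^2}2\sigma_3+zQ+M_0$, where $(M_0)_{12}=v_x$. The coefficients of $z^3$ and $z^2$ in the second equation of (\ref{inter}) give
$$
Q+\tfrac12A\sigma_3=\tilde Q+\tfrac12\sigma_3A,\qquad
M_0+AQ+\tfrac12B\sigma_3=\tilde M_0+\tilde QA+\tfrac12\sigma_3B .
$$
Their $(1,2)$ entries are (\ref{recon}).
\end{proof}

\section{Construction of the Breathers}\label{s4}
In this section we prove Theorem \ref{criterion}. We assume (BA) throughout. Until Subsection \ref{glue} we work on one interval $I=I_j$. There $\phi$ is a time-independent solution of (\ref{free}) with $\mu=\lambda_j=r_1^2+r_2^2$.

\subsection{Choice of the Spectral Parameters}
We take
$$
k_\pm=r_2\pm r_1 .
$$
These numbers are distinct and have positive real parts. To treat them together, write $k=r_2+r$ with $r=\pm r_1$. Then $(k^2-\mu)/2=rr_2$.

We use the coordinates $\xi,\eta$ defined by $f=(\xi+\eta,\xi-\eta)^T$. In these coordinates $\sigma_1=\operatorname{diag}(1,-1)$, the equation $f_x=U(k)f$ reads
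\begin{equation}\label{xeq}
\xi_x=(k/2-\phi)\eta,\qquad\eta_x=(k/2+\phi)\xi,
\end{equation}
and
\begin{equation}\label{Mk}
M(k)=\begin{pmatrix}\phi'&\alpha\\ \beta&-\phi'\end{pmatrix},\qquad
\alpha=(\phi-r)(\phi-r_2),\quad\beta=(\phi+r)(\phi+r_2).
\end{equation}
By (\ref{roots}), $\alpha\beta=\Omega^2-\phi'^2$. So the eigenvalues of $M(k)$ are $\pm\Omega$.

Since $\phi$ does not depend on $t$, (\ref{curv}) gives $M_x=[U,M]$. Hence a solution of (\ref{xeq}) which is an eigenvector of $M(k)$ at one point is an eigenvector, with the same eigenvalue, at all points. Let $p,q$ be nonzero solutions of (\ref{xeq}) with $M(k)p=\Omega p$ and $M(k)q=-\Omega q$. Then
\begin{equation}\label{f}
f=e^{i\Omega t}p+e^{-i\Omega t}q
\end{equation}
is a nonzero solution of (\ref{lax}). Wherever $\alpha\ne0$,
$$
\eta_p=\frac{\Omega-\phi'}{\alpha}\,\xi_p,\qquad\eta_q=\frac{-\Omega-\phi'}{\alpha}\,\xi_q,
$$
and so $\xi_p,\xi_q\ne0$ there. Put $h=\xi_p/\xi_q$. As $\phi$ is real analytic on $I$, the function $h$ is meromorphic near $I$. By (\ref{xeq}),
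\begin{equation}\label{heq}
\frac{h'}h=\frac{\Omega(k-2\phi)}{\alpha}=-\Omega\Big(\frac1{\phi-r}+\frac1{\phi-r_2}\Big).
\end{equation}
We write $f_\pm$ and $h_\pm$ for these objects when $k=k_\pm$. We write $\tilde v$ for the twofold transform of $\phi$ by $f_+,f_-$. Since $f_\pm(t+\pi/\Omega)=-f_\pm(t)$, the solution $\tilde v$ has period $\pi/\Omega$.

\begin{definition}
Let $a$ be an endpoint of $I$ and $\Lambda=\sqrt{\phi'(a)^2-\Omega^2}$. The pair $f_\pm$ is \textit{balanced at $a$ with sign} $\varsigma=\pm1$ if
$$
h_+(a)=h_-(a)=\frac{\varsigma\Lambda}{\phi'(a)-\Omega}.
$$
\end{definition}

At an endpoint, $\alpha\beta=-\Lambda^2\ne0$. So, by multiplying $p$ by a constant for each of $k_+,k_-$, we can make the pair balanced at any one endpoint with any prescribed sign.

\subsection{Boundary Values}
The next lemma is the heart of the construction. Note that the right hand sides in (\ref{trace}) do not contain $\lambda_j$.

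\begin{lemma}\label{boundary}
If $f_\pm$ is balanced at $a$ with sign $\varsigma$, then $\tilde v$ satisfies (\ref{trace}).
\end{lemma}

\begin{proof}
All functions are evaluated at $x=a$. Let $h$ be the common value of $h_\pm$, and let $Z=e^{2i\Omega t}$. The number $h$ is real, and
\begin{equation}\label{hrel}
(\phi'-\Omega)h=\varsigma\Lambda,\qquad\phi'+\Omega=\varsigma\Lambda h,\qquad h^2=\frac{\phi'+\Omega}{\phi'-\Omega}\ne1 .
\end{equation}
For either choice of $k$ we have $M(k)f=\Omega(e^{i\Omega t}p-e^{-i\Omega t}q)$. By (\ref{Mk}), the first coordinate of this identity is
\begin{equation}\label{W}
\alpha\eta=W\xi,\qquad W:=\Omega\,\frac{hZ-1}{hZ+1}-\phi' .
\end{equation}
The function $W(t)$ is the same for $k_+$ and $k_-$. By (\ref{hrel}),
$$
W=-\varsigma\Lambda\,\frac{Z+h}{1+hZ},\qquad\text{so}\qquad |W|=\Lambda .
$$

We can now write down the Darboux matrix at $x=a$. Consider
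$$
S(z):=2\sigma_3\big(M(z)-\phi'\sigma_1-i\im W-(\re W)\sigma_1\big).
$$
Since $Q=\phi J$ and $\sigma_3Q_x=\phi'\sigma_1$,
\begin{equation}\label{S}
S(z)=z^2+2\phi\,\sigma_1z+\big(2\phi^2-\mu-2i(\im W)\sigma_3-2(\re W)J\big).
\end{equation}
Conjugation by $J$ changes the signs of $\sigma_1$ and $\sigma_3$. Hence $J\overline{S(z)}J^{-1}=S(-\bar z)$. At $z=k_\pm$, the bracket in the definition of $S$ has the matrix
$$
\begin{pmatrix}-W&\alpha\\ \beta&\overline W\end{pmatrix}
$$
in the coordinates $\xi,\eta$. Its determinant is $-|W|^2+\Lambda^2=0$. Its first row is nonzero and annihilates $f_\pm$ by (\ref{W}). Therefore $S(k_\pm)f_\pm=0$, and $S=T$ by Proposition \ref{twofold}.

Now (\ref{S}) and (\ref{recon}) give
$$
\tilde v=\phi-2\phi=-\phi,\qquad \tilde v_x=\phi'+2\re W .
$$
Finally, by (\ref{W}) and (\ref{hrel}),
$$
\re W+\phi'=\frac{\Omega(h^2-1)}{h^2+1+2h\cos2\Omega t}=\frac{\Omega^2}{\phi'+\varsigma\Lambda\cos2\Omega t}.
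$$
This proves (\ref{trace}).
\end{proof}

\subsection{Bounded Intervals}
\begin{lemma}\label{transport}
Suppose that $I=[a,b]$ and that (BB) holds on $I$. If $f_\pm$ is balanced at $a$, then it is balanced at $b$, with some sign.
\end{lemma}

\begin{proof}
Consider the meromorphic functions
$$
G=\frac{h_+}{h_-},\qquad R=h_+^2\,\frac{\phi'-\Omega}{\phi'+\Omega}.
$$
The pair $f_\pm$ is balanced at an endpoint, with some sign, if and only if $G=R=1$ there.

Let $\Pi(s)=(s^2-y_1)(s^2-y_2)$. By (\ref{roots}), $\phi'^2-\Omega^2=-\Pi(\phi)$ and $2\phi''=-\Pi'(\phi)$. Hence
$$
\frac d{dx}\log\frac{\phi'-\Omega}{\phi'+\Omega}=\frac{2\Omega\phi''}{\phi'^2-\Omega^2}
=\Omega\sum_{m=1,2}\Big(\frac1{\phi-r_m}+\frac1{\phi+r_m}\Big).
$$
Together with (\ref{heq}) this gives
$$
\frac{G'}G=-\frac{2\Omega r_1}{\phi^2-y_1},\qquad
\frac{R'}R=-\frac{2\Omega r_1}{\phi^2-y_1}-\frac{2\Omega r_2}{\phi^2-y_2}.
$$
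We integrate from $a$ to $b$, passing above the real poles along small half circles. At a zero of $\phi^2-y_m$ we have $\phi=\pm r_m$ and $\phi'=\pm\Omega$, so the residue of $2\Omega r_m/(\phi^2-y_m)$ is $\pm1$. Each half circle therefore contributes a factor $-1$ to $G(b)/G(a)$ or $R(b)/R(a)$. By (\ref{between}), $\phi^2-y_m$ has the same sign at $a$ and $b$, so its number of zeros is even and these factors cancel. By (BB), the principal value integrals contribute the factor $1$. Thus $G(b)=G(a)=1$ and $R(b)=R(a)=1$.
\end{proof}

\subsection{Unbounded Intervals}
\begin{lemma}\label{decay}
If $I$ is unbounded, then $|\tilde v|+|\tilde v_x|\le Ce^{-c|x|}$ on $\R\times I$.
\end{lemma}

\begin{proof}
Here $E_j=0$, so $r_1>0$ and $r_1r_2=\Omega$. In particular $k_\pm$ are real. We treat $x\to+\infty$; for $x\to-\infty$ the two coordinate axes exchange their roles. We use the original coordinates of $\mathbb C^2$, and all limits below are exponentially fast and uniform in $t$.

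Since $\phi$ and $\phi'$ decay, $M(k_\pm)\to\pm\Omega\sigma_3$. So the direction of one of the eigenvectors $p,q$ tends to the first coordinate axis, and the direction of the other tends to the second. As $Q^*=-Q$,
$$
\partial_x\log|p|^2=k\,\frac{\langle p,\sigma_3p\rangle}{|p|^2},
$$
and the same holds for $q$. Hence the first of these two vectors grows exponentially and the second decays. By (\ref{f}), the direction of $f_\pm$ tends to the first axis.

It follows that $T_+(z)\to\operatorname{diag}(z-k_+,z+k_+)$. This limit is invertible at $z=k_-$, so the direction of $T_+(k_-)f_-$ also tends to the first axis. Then $T_-$ has a diagonal limit as well. Thus $A$ and $B$ are bounded, and their off-diagonal entries tend to zero. The lemma follows from (\ref{recon}).
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}\label{glue}
On $I_0$ and on $I_1$ choose pairs $f_\pm$ which are balanced at $a_0$ with the sign $+1$. By Lemma \ref{transport}, the pair on $I_1$ is balanced at $a_1$ with some sign. On $I_2$ choose a pair which is balanced at $a_1$ with that sign, and continue in this way up to $I_{N+1}$.

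Let $v$ be equal on each $I_j$ to the corresponding solution $\tilde v$. The functions $\phi$ and $\phi'$ are continuous. So, by Lemma \ref{boundary}, the values of $v$ and $v_x$ on the two sides of each $a_j$ agree for all $t$, and they are given by (\ref{trace}). Therefore
$$
iv_t+v_{xx}-(\lambda+V)v+2|v|^2v=0
$$
in the sense of distributions on $\R^2$, which means that $\psi=e^{i\lambda t}v$ solves (\ref{NLS}).

The function $v$ has period $\pi/\Omega$. By Lemma \ref{decay}, $v$ and $v_x$ decay exponentially, uniformly in $t$. In particular $\psi\in C(\R,\mathcal H^1)$. Finally $\phi(a_0)\ne0$, because $y_1>0$ on $I_0$. So (\ref{trace}) shows that $\partial_x|v|^2(t,a_0)$ is not constant in $t$. Hence $\psi$ is a breather.\qed

\section{Solution of the Matching Conditions}\label{s5}
\subsection{Formulation of the Estimates}
Fix a small $E_*>0$. For $|E|\le E_*$ let $\phi_E$ be the solution of
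$$
\phi''=\phi-2\phi^3,\qquad\phi'^2-\phi^2+\phi^4=E,
$$
which has a positive maximum at $x=0$. Thus $\phi_0=\sech x$. For $E\ne0$ the function $\phi_E^2$ is even and periodic, and we denote its least period by $\mathcal T(E)$. The function $\phi_E$ is positive if $E<0$ and changes sign if $E>0$.

Let $\mathcal Y=[3/8,5/8]$. For $y\in\mathcal Y$ let $s(y,E)$ be the first positive point at which $\phi_E^2=y$. It is a bounded continuous function. The following estimates are proved in Appendix \ref{app}.

\begin{proposition}\label{estimates}
\begin{enumerate}
\item[(A)] $\mathcal T$ is continuous for $E\ne0$, and $\mathcal T(E)=\log(1/|E|)+O(1)$.
\item[(B)] The function
$$
K(y,E):=\pv_0^{\mathcal T(E)}\frac{dx}{\phi_E^2-y}
$$
is continuous for $y\in\mathcal Y$ and $E\ne0$, and $K(y,E)\le-\log(1/|E|)+C$.
\item[(C)] There are continuous functions $c>0$ on $\mathcal Y\times[-E_*,E_*]$ and $\Sigma$ on $\mathcal Y^2\times[-E_*,E_*]$ such that, for $y\ne\rho$,
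$$
\pv_0^{s(\rho,E)}\frac{dx}{\phi_E^2-y}=-c(y,E)\log|\rho-y|+\Sigma(y,\rho,E).
$$
\item[(D)] As $E\to0^+$, uniformly for $\kappa$ in compact subsets of $(0,\infty)$,
$$
E\int_0^{\mathcal T(E)}\frac{dx}{\phi_E^2+\kappa E}\to\int_\R\frac{dx}{\sinh^2x+\kappa}.
$$
For $\kappa<1$ the limit is $2\arcsin\sqrt{1-\kappa}\,\big/\sqrt{\kappa(1-\kappa)}$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem \ref{square}}
We look for a soliton which equals $\phi_E$ inside the well or barrier, and rescale at the end. Put $\tau=|g|\ell^2/n^2$. Then $\tau\le C_0^{-2}$, so $\tau$ is as small as we wish.

The unknowns are
$$
(\delta_1,\delta_2,\varepsilon)\in\mathcal B:=[0,1/8]^2\times[\tau^2,\tau].
$$
In terms of them define
$$
E=-\varepsilon\sgn g,\qquad y_1=\frac{1-\delta_1-\delta_2}2,\qquad y_2=\frac{1+\delta_1+\delta_2}2,
$$
$$
\rho=y_1+\delta_1=y_2-\delta_2,\qquad L=n\mathcal T(E)+2s(\rho,E).
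$$
The numbers $y_1,y_2,\rho$ belong to $\mathcal Y$. Consider the continuous map on $\mathcal B$ given by
\begin{equation}\label{map}
\hat\delta_m=\exp\frac{nK(y_m,E)+2\Sigma(y_m,\rho,E)}{2c(y_m,E)}\quad(m=1,2),\qquad
\hat\varepsilon=\frac{|g|\ell^2\rho}{L^2}.
\end{equation}
By Proposition \ref{estimates}(B),(C), the exponent tends to $-\infty$ as $\tau\to0$, uniformly on $\mathcal B$ and in $n\ge1$. By Proposition \ref{estimates}(A), $L/n$ is comparable to $\log(1/\tau)$. So $\hat\varepsilon=\tau\rho\,(n/L)^2$ lies in $[\tau^2,\tau]$ for small $\tau$. Thus, if $C_0$ is large, the map sends $\mathcal B$ into itself. By Brouwer's theorem it has a fixed point. At the fixed point $\delta_1,\delta_2>0$.

Let
$$
I_1=[-s(\rho,E),\ n\mathcal T(E)+s(\rho,E)],\qquad\lambda=1+E/\rho>0,\qquad V_1=-E/\rho .
$$
The interval $I_1$ has length $L$, and $\lambda+V_1=1$. Put $\phi=\phi_E$ on $I_1$. At both endpoints $\phi^2=\rho$, and hence
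$$
\phi'^2-\lambda\phi^2+\phi^4=E-(\lambda-1)\rho=0 .
$$
So $\phi$ continues to a soliton for the potential $V_1\mathbf 1_{I_1}$.

Define $\Omega>0$ by $\Omega^2=E+y_1y_2$. Then $y_1,y_2$ are the roots in (\ref{roots}) on $I_1$. At the endpoints $\phi'^2-\Omega^2=\delta_1\delta_2>0$, and $E\ne\Omega^2$. This is (BA). Since $|\rho-y_m|=\delta_m$, Proposition \ref{estimates}(C) and (\ref{map}) give
$$
\pv_{I_1}\frac{dx}{\phi^2-y_m}=nK(y_m,E)-2c(y_m,E)\log\delta_m+2\Sigma(y_m,\rho,E)=0 .
$$
This is (BB). By Theorem \ref{criterion} there is a breather for $V_1\mathbf 1_{I_1}$, whose modulus at the endpoints of $I_1$ is $\sqrt\rho$.

Now translate and apply (\ref{scaling}) with $\gamma=L/\ell$. The interval becomes $[0,\ell]$, and by (\ref{map}) the value of the potential becomes
$$
\gamma^2V_1=\frac{\varepsilon L^2}{\rho\,\ell^2}\sgn g=g .
$$
The modulus of the breather at $x=0$ becomes $\sqrt\rho\,L/\ell$, which is comparable to $(n/\ell)\log(1/\tau)$.\qed

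\subsection{Proof of Theorem \ref{dense}}
Here we use solitons with many sign changes and with $y_1<0$ on all bounded intervals. We place the jumps of the potential close to maxima of $\phi$.

\medskip
\noindent\textit{Step 1. The parameters.}
After a small change we may assume that $V_1^*,\dots,V_N^*$ are distinct. Let $V^*_{j_*}$ be the smallest of them, and put $\ell_j=a_j^*-a_{j-1}^*$. Fix $w>0$ with $w^2<\min_{1\le j\le N}|V_j^*|$. The unknowns range over the box
$$
\mathcal B:\qquad |V_j-V_j^*|\le\delta,\quad|d_j-\ell_j|\le\delta\quad(1\le j\le N),\qquad\theta_0\le\theta\le1-\theta_0 .
$$
We decrease $\delta$ so that, on $\mathcal B$, we have $d_j>0$ and $V_j<-w^2$, and $V_{j_*}$ is strictly the smallest of the $V_j$. The number $\theta_0$ is chosen below.

Recall that $V_0=V_{N+1}=0$, and put $D_j=V_{j+1}-V_j$ for $0\le j\le N$. Then $D_{j_*-1}<0<D_{j_*}$ and $\sum D_j=0$. Define $s_0<\dots<s_N$ and $b_0,\dots,b_N$ by
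$$
s_{j_*-1}=-\theta d_{j_*},\qquad s_j-s_{j-1}=d_j,\qquad b_j=-w\coth(ws_j).
$$
None of the $s_j$ vanishes, and
\begin{equation}\label{b}
|b_j|>w,\qquad\frac{b_j-w}{b_j+w}=e^{2ws_j}.
\end{equation}
As $\theta\to0$, $b_{j_*-1}^2\to\infty$ while the other $b_j$ stay bounded. As $\theta\to1$, the same holds with $j_*$ in place of $j_*-1$. So we can fix $\theta_0\in(0,1/2)$ such that
\begin{equation}\label{faces}
\sum_{j=0}^ND_jb_j^2\quad\text{is negative for }\theta=\theta_0\text{ and positive for }\theta=1-\theta_0 .
\end{equation}

\medskip
\noindent\textit{Step 2. The soliton.}
Let $\epsilon>0$ be small. All estimates and limits below are uniform on $\mathcal B$ as $\epsilon\to0$. We consider a potential with the values $\epsilon^2V_j$, and take
$$
\lambda=1,\qquad\lambda_j=1+\epsilon^2V_j,\qquad\Omega=\epsilon w .
$$
We want $(\phi,\phi')=(\sqrt{\rho_j},\epsilon b_j)$ at the $j$-th jump. Starting from $E_0=0$, we therefore define, for $j=0,\dots,N$, the number $\rho_j$ as the larger root of
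$$
\epsilon^2b_j^2-\lambda_j\rho_j+\rho_j^2=E_j,
$$
and then put $E_{j+1}=E_j-\epsilon^2D_j\rho_j$. The point $(\sqrt{\rho_j},\epsilon b_j)$ lies on the curves (\ref{energy}) with both indices $j$ and $j+1$. By induction,
\begin{equation}\label{expand}
E_j=-\epsilon^2V_j+O(\epsilon^4),\qquad\rho_j=1-\epsilon^2b_j^2+O(\epsilon^4).
\end{equation}
Since $\sum D_j=0$, it follows that
\begin{equation}\label{F0}
F_0:=\epsilon^{-4}E_{N+1}=-\epsilon^{-2}\sum_{j=0}^ND_j\rho_j\to\sum_{j=0}^ND_jb_j^2 .
\end{equation}

Let $1\le j\le N$. Then $E_j>0$, and the curve (\ref{energy}) is the closed orbit of
$$
\sqrt{\lambda_j}\,\phi_{E_j/\lambda_j^2}(\sqrt{\lambda_j}\,x).
$$
As $\lambda_j=1+O(\epsilon^2)$, Proposition \ref{estimates}(A),(D) applies to this function. In particular its square has period $\mathcal T_j=\log\epsilon^{-2}+O(1)$.

The points $(\sqrt{\rho_{j-1}},\epsilon b_{j-1})$ and $(\sqrt{\rho_j},\epsilon b_j)$ are both reached within a distance $O(\epsilon)$ in $x$ from the maximum of $\phi$, because $\phi''$ is close to $-1$ there. Choose even integers $n_j$, depending only on $\epsilon$, such that $n_j\,\epsilon\log\epsilon^{-2}\to\ell_j$. Let $\phi$ on $I_j$ run from the first point to the second, making $n_j/2$ turns around the orbit. The length of $I_j$ is then $L_j=n_j\mathcal T_j+O(\epsilon)$. It depends continuously on the point of $\mathcal B$, and
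\begin{equation}\label{length}
\epsilon L_j\to\ell_j,\qquad n_j\to\infty,\qquad\epsilon n_j\to0 .
\end{equation}

If $F_0=0$, then $\phi$ extends to a soliton on $\R$. By (\ref{b}) and (\ref{expand}) this soliton satisfies (BA). On $I_j$, by (\ref{roots}) and (\ref{expand}),
\begin{equation}\label{y12}
y_1=-\epsilon^2(|V_j|-w^2)+O(\epsilon^4)<0,\qquad y_2=1+O(\epsilon^2).
\end{equation}

\medskip
\noindent\textit{Step 3. Condition (BB) for $m=1$.}
Put $\Theta(V)=2\arcsin(w/\sqrt{|V|})$. Choose integers $n_j'$, depending only on $\epsilon$, such that $\pi n_j'/n_j\to\Theta(V_j^*)$. Define
$$
F_{j,1}:=\frac1{n_j}\Big(\Omega\sqrt{-y_1}\int_{I_j}\frac{dx}{\phi^2-y_1}-\pi n_j'\Big).
$$
If $F_{j,1}=0$, then (BB) holds on $I_j$ for $m=1$. By (\ref{expand}) and (\ref{y12}),
$$
-\frac{y_1}{E_j}\to\kappa:=1-\frac{w^2}{|V_j|},\qquad\frac{\Omega\sqrt{-y_1}}{E_j}\to\sqrt{\kappa(1-\kappa)} .
$$
The interval $I_j$ differs from $n_j$ periods of $\phi^2$ by pieces of length $O(\epsilon)$ on which $\phi^2$ is close to $1$. So Proposition \ref{estimates}(D) gives
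\begin{equation}\label{F1}
F_{j,1}\to\Theta(V_j)-\Theta(V_j^*).
\end{equation}

\medskip
\noindent\textit{Step 4. Condition (BB) for $m=2$.}
Define
$$
F_{j,2}:=\Omega r_2\ \pv_{I_j}\frac{dx}{\phi^2-y_2}.
$$
By (\ref{soliton}), (\ref{energy}) and (\ref{roots}), on $I_j$ we have
$$
\phi\phi''-\phi'^2=-(\phi^4+E_j),\qquad
\phi'^2-\frac{\Omega^2}{y_2}\phi^2=(y_2-\phi^2)\Big(\phi^2+\frac{E_j}{y_2}\Big).
$$
Therefore
\begin{align*}
\frac d{dx}\log\left|\frac{r_2\phi'-\Omega\phi}{r_2\phi'+\Omega\phi}\right|
&=\frac{2\Omega}{r_2}\,\frac{\phi^4+E_j}{(\phi^2-y_2)(\phi^2+E_j/y_2)}\\
&=\frac{2\Omega r_2}{\phi^2-y_2}+\frac{2\Omega}{r_2}\Big(1-\frac{E_j/y_2}{\phi^2+E_j/y_2}\Big).
\end{align*}
The zeros of $r_2\phi'\pm\Omega\phi$ are simple and are not endpoints. Taking the principal value integral, we obtain
$$
F_{j,2}=\frac12\left[\log\left|\frac{r_2\phi'-\Omega\phi}{r_2\phi'+\Omega\phi}\right|\right]_{a_{j-1}}^{a_j}
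-\frac{\Omega}{r_2}\Big(L_j-\int_{I_j}\frac{E_j/y_2}{\phi^2+E_j/y_2}\,dx\Big).
$$
This shows that $F_{j,2}$ is continuous on $\mathcal B$. By (\ref{b}), the first term tends to $w(s_j-s_{j-1})=wd_j$. By Proposition \ref{estimates}(D), the last integral is $O(n_j)$. Using (\ref{length}) we conclude that
\begin{equation}\label{F2}
F_{j,2}\to w(d_j-\ell_j).
\end{equation}

\medskip
\noindent\textit{Step 5. Conclusion.}
The Poincar\'e-Miranda theorem \cite{Mi} states that a continuous map from a box in $\R^d$ to $\R^d$ has a zero if, for each $i$, its $i$-th component has opposite signs on the two faces perpendicular to the $i$-th axis. We pair $F_0$ with $\theta$, $F_{j,1}$ with $V_j$, and $F_{j,2}$ with $d_j$. The function $\Theta$ is strictly monotone. So, by (\ref{faces}), the limits in (\ref{F0}), (\ref{F1}) and (\ref{F2}) satisfy the sign conditions strictly. Hence for small $\epsilon$ the functions $F_0,F_{j,1},F_{j,2}$ have a common zero in $\mathcal B$.

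At this zero (BA) and (BB) hold. By Theorem \ref{criterion} there is a breather for the step well with values $\epsilon^2V_j$ and lengths $L_j$. We apply (\ref{scaling}) with $\gamma=1/\epsilon$ and translate the first jump to $a_0^*$. The result is a breather for the step well with values $V_j$ and lengths $\epsilon L_j$. By (\ref{length}), its jumps are within $\delta$ of the $a_j^*$ if $\epsilon$ is small.\qed

\subsection{Proof of Corollary \ref{cor}}
Let $\phi\in\mathcal S$. Its real and imaginary parts solve the same real linear equation of second order. Their Wronskian is constant and integrable, hence zero. So $\mathcal S$ is contained in the set $\mathcal C$ of complex multiples of real functions. This set is closed in the weighted norm of (\ref{relax}).

Let $\psi$ be a breather. The left hand side of (\ref{relax}) is a continuous periodic function of $t$, because $\mathcal S$ is invariant under phase rotations. If it vanished identically, then $\psi(t)\in\mathcal C$ for all $t$. Then $\im(\bar\psi\psi_x)=0$, and by (\ref{current}) the modulus $|\psi|$ would not depend on $t$. This contradicts the definition of a breather. So the left hand side of (\ref{relax}) has a positive time average.

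The first statement now follows from Theorem \ref{square}. Step wells are dense in the $\mathcal L^1$ norm among nonpositive integrable potentials, so the second follows from Theorem \ref{dense}. Finally, a continuous $V\le0$ vanishing at infinity is uniformly close to a step well all of whose jumps $|V_{j+1}^*-V_j^*|$ are small. A small change of the positions and values then produces a small change in the uniform norm. So the last statement also follows from Theorem \ref{dense}.\qed

\appendix
\section{Proof of Proposition \ref{estimates}}\label{app}
The function $\phi_E(x)$ is smooth in $(x,E)$ and $\phi_0=\sech x$. We choose $E_*$ so small that, for $|E|\le E_*$, we have $\phi_E>0$ and $\phi_E'<0$ on $(0,2]$, and $\phi_E(0)^2>3/4$, $\phi_E(2)^2<1/4$. Then $s(y,E)\in(0,2)$ is smooth. For $E\ne0$ we have $\mathcal T(E)>4$, and $\phi_E^2$ decreases on $[0,\mathcal T(E)/2]$.

\medskip
\noindent\textit{Proof of (A).}
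The function $Y=\phi_E^2$ satisfies
$$
Y'^2=4Y(Y-Y_-)(Y_+-Y),\qquad Y_-=-E+O(E^2),\quad Y_+=1+O(E).
$$
Hence
$$
\mathcal T(E)=\int_{\max(0,Y_-)}^{Y_+}\frac{dY}{\sqrt{Y(Y-Y_-)(Y_+-Y)}},
$$
which is continuous for $E\ne0$. The part $Y\ge1/2$ of the integral is bounded. For $Y\le1/2$ we have $(Y_+-Y)^{-1/2}=1+O(Y+|E|)$. Moreover
$$
\int_{\max(0,Y_-)}^{1/2}\frac{dY}{\sqrt{Y(Y-Y_-)}}=\log\frac1{|Y_-|}+O(1),
$$
and the same integral with an additional factor $Y+|E|$ is bounded. This proves (A).

\medskip
\noindent\textit{Proof of (B) and (C).}
Write $s=s(y,E)$ and put $c(y,E)=-1/(\phi_E^2)'(s)>0$. Since $s$ is the only zero of $\phi_E^2-y$ in $[0,2]$ and it is simple, the function
$$
\Gamma(x,y,E)=\frac1{\phi_E^2(x)-y}+\frac{c(y,E)}{x-s}
$$
extends continuously to $[0,2]\times\mathcal Y\times[-E_*,E_*]$. For $0<X\le2$ with $X\ne s$,
\begin{equation}\label{pvX}
\pv_0^X\frac{dx}{\phi_E^2-y}=-c\log|X-s|+c\log s+\int_0^X\Gamma\,dx .
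\end{equation}
The quotient $|s(\rho,E)-s(y,E)|/|\rho-y|$ extends to a positive continuous function. So (\ref{pvX}) with $X=s(\rho,E)$ gives (C).

With $X=2$, (\ref{pvX}) shows that the principal value integral over $[0,2]$ is continuous and bounded. On $[2,\mathcal T/2]$ we have $0\le\phi_E^2<1/4$, so the integrand is regular and at most $-1/y<-1$. As $\phi_E^2$ is even and periodic, $K$ is twice the integral over $[0,\mathcal T/2]$. Thus $K$ is continuous and $K\le-\mathcal T+C$. With (A) this gives (B).

\medskip
\noindent\textit{Proof of (D).}
For $E>0$ the function $\phi_E$ decreases from its maximum to $0$ on $[0,\mathcal T/2]$. Hence
$$
E\int_0^{\mathcal T}\frac{dx}{\phi_E^2+\kappa E}
=2E\int_0^{\phi_E(0)}\frac{d\phi}{(\phi^2+\kappa E)\sqrt{E+\phi^2-\phi^4}} .
$$
The part $\phi\ge1/2$ is $O(E)$. In the remaining part we substitute $\phi=\sqrt E\sinh u$ and obtain
$$
2\int_{0\le\sqrt E\sinh u\le1/2}\frac1{\sinh^2u+\kappa}\Big(1-\frac{\phi^4}{E+\phi^2}\Big)^{-1/2}du .
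$$
The last factor lies between $1$ and $2$, does not depend on $\kappa$, and tends to $1$ for each fixed $u$. Dominated convergence gives the limit, uniformly in $\kappa$. For $\kappa<1$ the substitution $\zeta=\tanh u$ yields
$$
\int_\R\frac{du}{\sinh^2u+\kappa}=\int_{-1}^1\frac{d\zeta}{\kappa+(1-\kappa)\zeta^2}
=\frac{2\arcsin\sqrt{1-\kappa}}{\sqrt{\kappa(1-\kappa)}} .
$$
This completes the proof.\qed

\end{document}
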